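\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ps}{P_{\mathrm{sub}}}
\newcommand{\Tr}{\operatorname{Tr}^{+}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
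\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}

\title[Melrose's conjecture]{Melrose's conjecture on the Levi condition\\
for weakly hyperbolic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L30; Secondary 35L80, 35R25, 26E10}
\keywords{Weakly hyperbolic operators, well-posedness of the Cauchy problem,
Ivrii--Petkov--H\"ormander condition, change of spectral type,
quasianalytic coefficients}

\begin{document}

\begin{abstract}
For a hyperbolic operator of any order whose Cauchy problem is well-posed in
$C^\infty$, the distance from the subprincipal symbol to the
Ivrii--Petkov--H\"ormander interval is shown to be $O(e\log(1/e))$ as the real
eigenvalue $e$ of the Hamilton map tends to zero. Melrose conjectured the bound
$O(e)$. We prove that his conjecture holds for coefficients in a
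Denjoy--Carleman class if and only if the class is quasianalytic. Thus it is
true for analytic coefficients and false for smooth ones. For families of wave
operators on nilpotent groups of step two, our necessary conditions are also
sufficient.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the Cauchy problem
\begin{equation}\label{CP}
\left\{\quad
\begin{aligned}
P(x,D)u&=f &&\text{in }\Omega,\\
u&=0 &&\text{for }x_0<T.
\end{aligned}
\right.
\end{equation}
Here $\Omega\subseteq\R^d$ is open, $d\ge2$, $x=(x_0,\dots,x_{d-1})$,
$D=-i\partial$, and $P$ is a differential operator of order $m\ge2$ with
$C^\infty$ coefficients. The principal symbol $p$ is always supposed to be
hyperbolic: with $\theta=(1,0,\dots,0)$, we have $p(x,\theta)=-1$, and
$\tau\mapsto p(x,\xi+\tau\theta)$ has only real zeros for real $\xi$. Fix an
open interval $I$ and put $\Omega_I=\{x\in\Omega: x_0\in I\}$. We call
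\eqref{CP} \emph{well-posed} if it has exactly one solution
$u\in C^\infty(\Omega)$ for each $T\in I$ and each $f\in C_0^\infty(\Omega)$
that vanishes for $x_0<T$.

Well-posedness restricts the subprincipal symbol
$\Ps=P_{m-1}+\frac i2\sum_j\partial_{x_j}\partial_{\xi_j}p$ on the set of
multiple characteristics
\[
\Sigma=\{\rho=(x,\xi):\ \xi\ne0,\ p(\rho)=0,\ dp(\rho)=0\}.
\]
For $\rho\in\Sigma$, write $p(\rho+X)=Q_\rho(X)+O(|X|^3)$. The Hamilton map
$F_\rho$ is defined by $Q_\rho(X,Y)=\sigma(X,F_\rho Y)$, where
$\sigma=d\xi\wedge dx$ and $Q_\rho(\cdot,\cdot)$ is the polarized form. Its
eigenvalues are purely imaginary, except for at most one pair of simple real
eigenvalues $\pm e(\rho)$ with $e(\rho)>0$. If this pair is present, $\rho$ is
called \emph{effectively hyperbolic}. Otherwise we set $e(\rho)=0$. Let
$\Tr F_\rho$ be the sum of the positive imaginary parts of the eigenvalues.

The theorem of \textsc{Ivrii--Petkov} \cite{IP} and \textsc{H\"ormander}
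\cite{Ho77} says that, for a well-posed problem and $\rho\in\Sigma$ over
$\Omega_I$,
\begin{equation}\label{IPH}
e(\rho)=0\quad\Longrightarrow\quad
\Ps(\rho)\in[-\Tr F_\rho,\Tr F_\rho].
\end{equation}
This includes the case $Q_\rho=0$. If, on the other hand, $e>0$ throughout
$\Sigma$, then the problem is locally well-posed for all lower-order terms; see
\textsc{Melrose} \cite{Me}, \textsc{Iwasaki} \cite{Iw}, and the account in
\textsc{Nishitani} \cite{Ni17}.

An example shows what can happen between these two cases. On $\R^4$, let
\begin{equation}\label{example}
P=-D_t^2+\bigl(D_x+t\,a(z)D_y\bigr)^2+b(z)D_y,
\end{equation}
with $a$ real. Then $e=|a(z)\eta|$, $\Tr F=0$, and $\Ps=b(z)\eta$. For $a=1$,
$b=-i(4k+1)$, and functions of $(t,y)$ alone, this is the operator of
\textsc{Qi} \cite{Qi}, whose solutions lose $k$ derivatives. A real $b$ acts
differently. The WKB approximation suggests that it amplifies a wave crossing
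$\Sigma$ by a factor of about $\exp(\pi|b|/(2|a|))$. This factor does not grow
with the frequency, but it may be unbounded near the zeros of $a$. In both
cases the quotient $b/a$ matters, whereas \eqref{IPH} only asks that $b$ vanish
where $a$ does.

For compact $K\subset\Omega_I$, let
$\Sigma_K=\{(x,\xi)\in\Sigma: x\in K,\ |\xi|=1\}$. The uniform version of
\eqref{IPH} is
\begin{equation}\label{Mel}
\dist\bigl(\Ps(\rho),[-\Tr F_\rho,\Tr F_\rho]\bigr)\le C_K\,e(\rho),
\qquad\rho\in\Sigma_K.
\end{equation}
We follow \textsc{Nishitani} \cite{Ni16} in attributing to \textsc{Melrose} the
conjecture that \eqref{Mel} is necessary for well-posedness. In \cite{Ni16}, a
strict form of this condition is shown to give well-posedness in all Gevrey
classes for certain operators on which $e$ vanishes along a hypersurface of
$\Sigma$, and the lack of necessary conditions in such situations is pointed
out. Other changes of spectral type are studied by
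\textsc{Bernardi--Parenti--Parmeggiani} \cite{BPP} and
\textsc{Bernardi--Nishitani} \cite{BN25a,BN25b}. All these works suppose that
$\Sigma$ is a manifold.

We settle the conjecture with no assumption on $\Sigma$ or on the
multiplicities. Let $M=(M_k)$ be a nondecreasing, logarithmically convex
sequence with $M_0=1$. The Denjoy--Carleman class $C^M$ consists of the
functions that locally satisfy
$|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,M_{|\alpha|}$. It is
quasianalytic if $\sum_k M_{k-1}/(kM_k)=\infty$. The choice $M_k=1$ gives the
analytic functions, while the Gevrey classes of order greater than one are not
quasianalytic.

\begin{theorem}\label{main}
\textup{(a)} Let \eqref{CP} be well-posed and let $K\subset\Omega_I$ be
compact. Then there is a constant $C$ such that, on $\Sigma_K$,
\begin{align}
|\Im\Ps|&\le C\,e,\label{im}\\
|\Re\Ps|&\le\Tr F+C\,e\log(2+1/e),\label{re}
\end{align}
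where the last term is read as zero if $e=0$.

\textup{(b)} If, moreover, the coefficients of $P$ belong to a quasianalytic
class $C^M$, in particular if they are real analytic, then \eqref{Mel} holds.

\textup{(c)} If $C^M$ is not quasianalytic, there are real $a,b\in C^M(\R)$
such that the Cauchy problem for \eqref{example} is well-posed, although
\[
e(\rho_j)\to0,\qquad \Tr F_{\rho_j}=0,\qquad
\Ps(\rho_j)=e(\rho_j)\log\bigl(1/e(\rho_j)\bigr)>0
\]
along a sequence $\rho_j$ in some $\Sigma_K$. Hence \eqref{Mel} fails, and the
logarithm in \eqref{re} is optimal.
\end{theorem}

\begin{remark}
(a) The link between $|\Im\Ps|/e$ and the number of lost derivatives goes back
to \cite{IP}, and we claim no novelty for \eqref{im}. We prove it along the way
because it is needed for \eqref{re}.

(b) Conditions \eqref{im}, \eqref{re} are also sufficient for a class of
operators in which the spectral type may change freely; see
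Theorem~\ref{nil}. They are not sufficient in general, since there is an
ill-posed operator with $\Ps=0$; see \textsc{Bernardi--Nishitani} \cite{BN08}
and \cite{Ni17}.
\end{remark}

The proof grows out of an idea of \textsc{Dreher--Witt} \cite{DW}. For systems
that degenerate at $t=0$, they view the secondary symbol as the residue of a
Fuchsian term $t^{-1}A_1$. They compensate this term by a power of $t$ whose
exponent varies from point to point and whose singularity is smoothed out on a
scale depending on the frequency. The exponent then measures the loss of
regularity. We carry this device over to an arbitrary effectively hyperbolic
point. The role of $t$ is taken by an eigencoordinate $y_0$ of $F_\rho$, and
the smoothed power is
\[
(y_0-i)^{\zeta(\rho)},\qquad
\zeta(\rho)=-\frac12-i\,\frac{\Ps(\rho)+\Tr F_\rho}{2e(\rho)}.
\]
The real part of $\zeta$ corresponds to the exponent in \cite{DW}. The
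imaginary part, which costs no derivatives, is responsible for \eqref{re}.

As in \cite{IP,Ho77}, we test an a priori inequality on asymptotic solutions.
To detect $\Im\zeta$, however, one cannot fix $\rho$ and let the frequency tend
to infinity. The frequency has to stay below a fixed power of $1/e$. The
obstacle is that the symplectic map taking $Q_\rho$ to normal form is not
controlled by $e$.

Section~\ref{forms} removes this obstacle by means of an approximate normal
form with polynomial bounds. Section~\ref{ampl} sets up the amplitudes that
multiply the smoothed power and solves their transport equation.
Theorem~\ref{main}\,(a) is proved in Section~\ref{proof}.
Section~\ref{appl} contains the proofs of (b) and (c) and the sufficiency
result, where a weight of the kind used in \cite{DW} yields the energy
estimate. Two arguments of a standard nature are placed in the appendices.

\section{Hyperbolic quadratic forms}\label{forms}

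\subsection{The classes $\cQ(C_0)$}

Put $\vt=(0,\theta)\in\R^{2d}$. For a real quadratic form $Q$ on $\R^{2d}$, let
$\|Q\|=\sup_{|X|=1}|Q(X)|$. This is also the norm of its Hamilton map $F$.

\begin{definition}
For $C_0\ge1$, the class $\cQ(C_0)$ consists of all $Q$ of negative index one
such that $F$ has an eigenvalue $e>0$ and
\[
\|Q\|\le C_0,\qquad \|Q\|\le-C_0\,Q(\vt).
\]
\end{definition}

For such $Q$, the eigenvalues $\pm e$ are algebraically simple and all others
are purely imaginary; see \cite[Theorem 21.5.3]{Ho}.

\begin{lemma}\label{class}
For compact $K\subset\Omega$, there is a $C_0$ such that one of the forms
$\pm Q_\rho$ belongs to $\cQ(C_0)$ whenever $\rho\in\Sigma_K$ and $e(\rho)>0$.
\end{lemma}

\begin{proof}
By the theorem of \textsc{Bronshtein} \cite{Br}, see also \cite{Wa}, the
ordered zeros $\tau_j(x,\xi)$ of $\tau\mapsto p(x,\xi+\tau\theta)$ are locally
Lipschitz. At $\rho$, two of them vanish, say $\tau_k$ and $\tau_{k+1}$. Write
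$p=\tau_k\tau_{k+1}r$, where $r$ is, up to sign, the product of the others.
Since $\tau_j(\rho+s\vt)=\tau_j(\rho)-s$, we get $Q_\rho(\vt)=r(\rho)$. The
Lipschitz bound then gives $\|Q_\rho\|\le C|Q_\rho(\vt)|$, uniformly on
$\Sigma_K$.

If $e(\rho)>0$, then $Q_\rho\ne0$, and we choose $Q=\pm Q_\rho$ with
$Q(\vt)<0$. By Hurwitz's theorem,
$Q(X+s\vt)=\pm\lim_{\ve\to0}\ve^{-2}p(\rho+\ve X+\ve s\vt)$ has only real zeros
$s$. Hence $Q\ge0$ on the $Q$-orthogonal complement of $\vt$, and $Q$ has
negative index one.
\end{proof}

\subsection{An approximate normal form}

Points of $\R^{2d}$ in the new coordinates are written
$Y=(y_0,y';\eta_0,\eta')$.

\begin{proposition}\label{normal}
Let $Q\in\cQ(C_0)$, $0<h\le\min\{e^2,1/2\}$, and $\gamma=h^{2d}$. There is a
linear symplectic map $S$ of $\R^{2d}$ with the following properties, where $C$
depends only on $d$ and $C_0$.

\textup{(a)} $\|S\|\le Ch^{-3d}$.

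\textup{(b)} There are $\mu_k>0$ and a quadratic form $r$ such that
\[
Q(SY)=2e\,y_0\eta_0+\sum_{k=1}^{d-1}\mu_k(y_k^2+\eta_k^2)-r(y',\eta'),
\qquad
\|r\|+\Bigl|\sum_k\mu_k-\Tr F\Bigr|\le Ch.
\]

\textup{(c)} $S^{-1}(\gamma\vt)=(1,y^*;-\nu,\eta^*)$, where
$|y^*|+|\eta^*|\le C$ and $C^{-1}h^{4d}\le\nu\le Ch^{2d}$.
\end{proposition}

\begin{proof}
Let $\pi_\pm$ be the spectral projections of $F$ for $\pm e$, and let
$\pi=1-\pi_+-\pi_-$ have range $W$. On the circles $|s\mp e|=e/2$, we have
$|\det(s-F)|\ge(e/2)^{2d}$. Cramer's rule and the Riesz integral give
\[
\|\pi_\pm\|+\|\pi\|\le Ce^{-2d}\le Ch^{-d}.
\]
As $F$ is skew with respect to $\sigma$, two generalized eigenspaces are
orthogonal for both $\sigma$ and $Q$ unless their eigenvalues add up to zero.
Thus $W$ and the plane $\ker\pi$ are symplectic and mutually orthogonal. The
form $Q$ is indefinite on this plane, so $Q\ge0$ on $W$.

\emph{The basis of $\ker\pi$.} Put $\vt_\pm=\pi_\pm\vt$ and
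$\varkappa=-Q(\vt_-,\vt_+)/e=-\sigma(\vt_-,\vt_+)$. From
$2Q(\vt_-,\vt_+)\le Q(\vt)\le-e/C_0$, we obtain
$(2C_0)^{-1}\le\varkappa\le Ch^{-2d}$. The vectors
\[
X_+=\gamma\vt_+,\qquad X_-=-(\gamma\varkappa)^{-1}\vt_-
\]
have length at most $Ch^{-3d}$. They satisfy $\sigma(X_-,X_+)=1$ and
$Q(y_0X_++\eta_0X_-)=2e\,y_0\eta_0$. Moreover,
$\gamma(\vt_++\vt_-)=X_+-\nu X_-$ with $\nu=\gamma^2\varkappa$, which obeys the
bounds in (c).

\emph{The basis of $W$.} The form $Q_h(X)=Q(X)+h^{4d}|\pi X|^2$ is positive
definite on $W$. Williamson's theorem provides a symplectic map
$S'\colon\R^{2d-2}\to W$ with $Q_h\circ S'=\sum_k\mu_k(y_k^2+\eta_k^2)$. Then
$\sum_k\mu_k=\Tr F_h$, where $F_h$ is the Hamilton map of $Q_h$.

By Ostrowski's theorem, the eigenvalues of two bounded $2d\times2d$ matrices at
distance $\ve$ can be paired off within $C\ve^{1/(2d)}$; see
\cite[Chap.~VIII]{Bh}. Since $\|F_h-F\|\le Ch^{2d}$, this yields
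$|\sum_k\mu_k-\Tr F|\le Ch$.

Now let $r=h^{4d}|S'\cdot|^2$. The sum of the moduli of the eigenvalues of a
matrix is at most the sum of its singular values. Applied to the Hamilton map
of the nonnegative form $Q\circ S'$, this says that
\[
2\Tr F\le\tr(Q\circ S')=2\sum_k\mu_k-\tr r.
\]
Because $r\ge0$, it follows that $\|r\|\le\tr r\le Ch$. In particular,
$\|S'\|\le Ch^{-2d}$.

Set $SY=y_0X_++\eta_0X_-+S'(y',\eta')$. Then (a) and (b) hold. Up to sign, the
components of $y^*,\eta^*$ are the symplectic products of $\gamma\vt$ with the
columns of $S'$. They are therefore bounded, which completes (c).
\end{proof}

\section{Amplitude spaces}\label{ampl}

Fix $Q,h,\gamma,S$ as in Proposition~\ref{normal} and a number $c\in\C$ with
$|c|\le C_0$. In this section, constants may depend on $d$, $C_0$, and the
integers $j,k,l$ below. They never depend on $Q$, $c$, or $h$. We put
\begin{equation}\label{w}
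w(y_0)=\exp(\nu y_0)\,(y_0-i)^\zeta,\qquad
\zeta=-\frac12-i\,\frac{c+\Tr F}{2e},
\end{equation}
where $\arg(y_0-i)\in(-\pi,0)$. Note that $|\zeta|\le Ch^{-1/2}$. Further, let
\[
R=h^{-4d-2},\qquad \cI=[-R,1],\qquad A=7d+2.
\]

With the normalized Hermite functions $\mathcal H_\kappa$,
$\kappa\in\N^{d-1}$, define
\[
\phi_\kappa(y')=\exp(-\eta^*\cdot y')\,\mathcal H_\kappa(y'-iy^*).
\]
The operators $y'-iy^*$ and $D_{y'}-i\eta^*$ act on the $\phi_\kappa$ exactly
as $y'$ and $D_{y'}$ act on the $\mathcal H_\kappa$. By
Proposition~\ref{normal}\,(c), $C^{-1}\le\|\phi_\kappa\|_{L^2}\le C$ for
$|\kappa|\le l$.

\begin{definition}
The space $\cA_l$ consists of the sums
$g=\sum_{|\kappa|\le l}g_\kappa(y_0)\phi_\kappa(y')$ with
$g_\kappa\in C^\infty(\cI)$. It carries the norms
\[
|g|_k=\max_{|\kappa|\le l}\,\max_{j\le k}\,h^j\sup_{\cI}|g_\kappa^{(j)}|.
\]
For a polynomial $q$ on $\R^{2d}$, we set $[q]g=w^{-1}\tilde q^{\,W}(wg)$,
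where $\tilde q(Y)=q(SY-i\gamma\vt)$ and the superscript $W$ denotes Weyl
quantization.
\end{definition}

\begin{lemma}\label{action}
\textup{(a)} If $q$ has degree at most $j$ and coefficients bounded by $1$,
then $[q]$ maps $\cA_l$ to $\cA_{l+j}$, and $|[q]g|_k\le Ch^{-Aj}|g|_{k+j}$.

\textup{(b)} We have $[Q+c]=L+E$, where
\[
(Lg)_\kappa=-2ie\,(y_0-i)\,g_\kappa'+2(\kappa\cdot\mu)\,g_\kappa,
\]
and $E\colon\cA_l\to\cA_{l+2}$ satisfies $|Eg|_k\le Ch|g|_k$.
\end{lemma}

\begin{proof}
By Proposition~\ref{normal}\,(c),
\[
SY-i\gamma\vt=S(y_0-i,\ y'-iy^*;\ \eta_0+i\nu,\ \eta'-i\eta^*).
\]
Multiplication by $y_0-i$ costs a factor $CR$. The operator
\begin{equation}\label{conj}
w^{-1}(D_{y_0}+i\nu)w=D_{y_0}-i\zeta(y_0-i)^{-1}
\end{equation}
costs one derivative and a factor $Ch^{-1}$. The remaining components are
bounded from $\cA_l$ to $\cA_{l+1}$. As $\|S\|R\le Ch^{-A}$, this proves (a)
for $j=1$. The general case follows, since the Weyl quantization of a product of
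affine functions is the symmetrized product of their quantizations.

For (b), write
\[
Q\circ S+c=\bigl(2e\,y_0\eta_0+c+\Tr F\bigr)
+\sum_k\mu_k(y_k^2+\eta_k^2-1)+\Bigl(\sum_k\mu_k-\Tr F-r\Bigr).
\]
We have $(y_0\eta_0)^W=y_0D_{y_0}-i/2$. By \eqref{conj} and the choice of
$\zeta$, the first bracket contributes $2e(y_0-i)D_{y_0}$. The middle sum
multiplies $\phi_\kappa$ by $2\kappa\cdot\mu$. The last bracket defines $E$. It
involves only $(y',\eta')$ and has coefficients $O(h)$.
\end{proof}

The next bound is uniform although the exponents $\kappa\cdot\mu/e$ may be
large. What matters is that they are all nonnegative.

\begin{lemma}\label{transport}
The operator $L$ has a right inverse $G\colon\cA_l\to\cA_l$ with
$|Gf|_k\le Ch^{-2/3}|f|_k$.
\end{lemma}

\begin{proof}
With $\omega=\kappa\cdot\mu/e\ge0$, put
\[
(Gf)_\kappa(y_0)=\frac1{2ie}\int_{y_0}^1
(y_0-i)^{-i\omega}(s-i)^{i\omega}\,\frac{f_\kappa(s)}{s-i}\,ds.
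\]
Differentiation shows that $LG=1$. Since $\arg(s-i)$ increases with $s$,
\[
\bigl|(y_0-i)^{-i\omega}(s-i)^{i\omega}\bigr|
=\exp\bigl(\omega\arg(y_0-i)-\omega\arg(s-i)\bigr)\le1,\qquad y_0\le s.
\]
Therefore $|Gf|_0\le Ce^{-1}(\log R)|f|_0\le Ch^{-2/3}|f|_0$. For $g=Gf$, we
have
\[
hg_\kappa'=\frac{h}{2ie\,(y_0-i)}
\bigl(2(\kappa\cdot\mu)g_\kappa-f_\kappa\bigr).
\]
As $h\le e$ and $\kappa\cdot\mu\le C$, induction on $k$ gives the remaining
estimates.
\end{proof}

Finally, we turn amplitudes into functions of $z\in\R^d$. Let $\|\cdot\|$ be
the $L^2$ norm and
$\|v\|_{(k)}=\sum_{|\alpha|+|\beta|\le k}\|z^\alpha D^\beta v\|$. By
\cite[Theorem 18.5.9]{Ho}, there is a unitary operator $U$ preserving
$\cS(\R^d)$ such that $U^{-1}q^WU=(q\circ S)^W$. If $g\in\cA_l$ vanishes near
the endpoints of $\cI$, we extend $wg$ by zero and set
$\cT g=U(wg)\in\cS(\R^d)$.

\begin{lemma}\label{realize}
For such $g$ and every polynomial $q$,
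\[
q^W(z,D_z-i\gamma\theta)\,\cT g=\cT[q]g.
\]
If $g$ vanishes for $y_0$ outside a closed set $\cI'\subseteq\cI$, then
\[
\|\cT g\|_{(k)}\le Ch^{-Ak}\,|g|_k\,\|w\|_{L^2(\cI')}.
\]
\end{lemma}

\begin{proof}
The identity follows from the definitions, and the estimate for $k=0$ from the
unitarity of $U$. Each $z^\alpha D^\beta$ equals $q^W(z,D_z-i\gamma\theta)$ for
some $q$ of degree $|\alpha|+|\beta|$ with bounded coefficients. Now apply
Lemma~\ref{action}\,(a), noting that $[q]$ does not enlarge supports in $y_0$.
\end{proof}

\section{Well-posed Cauchy problems}\label{proof}

This section contains the proof of Theorem~\ref{main}\,(a). We assume that
\eqref{CP} is well-posed and fix a compact set $K\subset\Omega_I$.

\subsection{Reduction to polynomial symbols}

The Weyl symbol of $P$ is a sum $\sum_kp_{m-k}$ of homogeneous terms, with
$p_m=p$ and $p_{m-1}=\Ps$. For $\rho\in\Sigma_K$, Taylor expansion in $\ve$
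gives
\begin{equation}\label{taylor}
\sum_k\ve^{2k-2}p_{m-k}(\rho+\ve X)\sim\sum_{j\ge0}\ve^jq_j(X),
\qquad q_0=Q_\rho+\Ps(\rho).
\end{equation}
Here $q_j$ is a polynomial of degree at most $j+2$, with coefficients bounded
on $\Sigma_K$.

\begin{proposition}\label{rescaled}
There is an $N\in\N$ with the following property. For each $J\ge1$, there is a
$C_J$ such that
\begin{equation}\label{apriori}
\|v\|\le C_J\lambda^{N+m}\Bigl(
\Bigl\|\sum_{j<J}\lambda^{-j/2}q_j^W(z,D_z-i\gamma\theta)v\Bigr\|_{(N)}
+\lambda^{-J/2}\|v\|_{(N+m+J+2)}\Bigr)
\end{equation}
for all $\rho\in\Sigma_K$, $\lambda\ge1$, $0<\gamma\le1$, and $v\in\cS(\R^d)$.
\end{proposition}

\begin{proof}
Let $K_1\subset\Omega_I$ be a compact neighborhood of $K$, and take $N$ from
Lemma~\ref{carleman} for $K_1$. That lemma involves $P$ only on $K_1$, so we
may cut off the coefficients outside a neighborhood of $K_1$. Choose
$\psi\in C_0^\infty(\R^d)$ equal to $1$ near $0$ with $K+\supp\psi\subset K_1$.

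Let $\rho=(x^0,\xi^0)$, $\Gamma=\gamma\lambda^{1/2}$, and
$\tilde v(z)=\psi(\lambda^{-1/2}z)v(z)$. Inserting
\[
u(x)=\exp(i\lambda x\cdot\xi^0+\Gamma x_0)\,
\tilde v\bigl(\lambda^{1/2}(x-x^0)\bigr)
\]
into \eqref{carl}, we get
$\|\tilde v\|\le C\lambda^{N+m}\|P_\lambda\tilde v\|_{(N)}$, where
\[
P_\lambda=\lambda^{1-m}P\bigl(x^0+\lambda^{-1/2}z,\
\lambda\xi^0+\lambda^{1/2}(D_z-i\gamma\theta)\bigr).
\]
The Weyl symbol of $P_\lambda$ is the left-hand side of \eqref{taylor} with
$\ve=\lambda^{-1/2}$, evaluated at $X-i\gamma\vt$. By Taylor's formula,
$P_\lambda$ differs from the sum in \eqref{apriori} by a differential operator
of order at most $m$ whose coefficients, with all their derivatives, are
$O(\lambda^{-J/2}\jp z^{J+2})$. The case $J=0$ shows that
$\|P_\lambda v\|_{(N)}\le C\|v\|_{(N+m+2)}$. Together with
$\|v-\tilde v\|_{(k)}\le C\lambda^{-J/2}\|v\|_{(k+J)}$, these facts imply
\eqref{apriori}.
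\end{proof}

\subsection{Proof of Theorem~\ref{main}\,(a)}

In view of \eqref{IPH}, only points $\rho\in\Sigma_K$ with $e=e(\rho)>0$ need
to be considered. Let $\epsilon(\rho)=\pm1$ be the sign from Lemma~\ref{class}.
We apply Section~\ref{ampl} with
\[
Q=\epsilon(\rho)Q_\rho,\qquad c=\epsilon(\rho)\Ps(\rho),
\]
enlarging $C_0$ if necessary. We also multiply all $q_j$ by $\epsilon(\rho)$,
which leaves \eqref{apriori} intact and makes $q_0=Q+c$. Put
\[
\lambda=h^{-6A-2},\qquad B=(7A+2)(N+m),\qquad J=3B+3.
\]
The choice of $\lambda$ ensures that
\begin{equation}\label{small}
\lambda^{-j/2}h^{-A(j+2)}\le h^j,\qquad j\ge1.
\end{equation}
Below, $0<h\le\min\{e^2,h_0\}$, where $h_0\le1/2$ is sufficiently small. Both
$h_0$ and the constants $C$ are independent of $\rho$ and $h$.

\medskip
\noindent\textbf{First step (Construction of an amplitude).}
\emph{Let $V=E+\sum_{1\le j<J}\lambda^{-j/2}[q_j]$. There is a $g\in\cA_l$,
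with $l$ depending only on $J$, such that for every $k$,}
\begin{equation}\label{amp}
|g-\phi_0|_k\le C_kh^{1/3},\qquad |(L+V)g|_k\le C_kh^{J/3}.
\end{equation}

\begin{proof}
Lemma~\ref{action} and \eqref{small} give $|Vf|_k\le Ch|f|_{k+J+1}$, and $V$
raises the index $l$ by at most $J+1$. By Lemma~\ref{transport},
$|GVf|_k\le Ch^{1/3}|f|_{k+J+1}$. Set $g=\sum_{j<J}(-GV)^j\phi_0$. Since
$L\phi_0=0$, we have $(L+V)g=V(-GV)^{J-1}\phi_0$, and \eqref{amp} follows.
\end{proof}

\noindent\textbf{Second step (A bound for the growth of $w$).}
\emph{We have}
\begin{equation}\label{growth}
\|w\|_{L^2(\cI)}\le Ch^{-B}\|w\|_{L^2(0,1)}.
\end{equation}

\begin{proof}
Let $\cE=[-R,1-R]\cup[0,1]$. Choose $\chi\in C_0^\infty((-R,1))$ equal to $1$
on $\cI\setminus\cE$, with derivatives bounded independently of $R$, and put
$v=\cT(\chi g)$. By \eqref{amp}, $\|g(y_0,\cdot)\|\ge C^{-1}$ for all $y_0$.
Thus
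\[
\|w\|_{L^2(\cI\setminus\cE)}\le C\|v\|.
\]

By Lemma~\ref{realize}, the sum in \eqref{apriori} equals
\[
\cT\bigl(\chi(L+V)g\bigr)+\cT f,\qquad f=(L+V)(\chi g)-\chi(L+V)g.
\]
The amplitude $f$ vanishes for $y_0\notin\cE$, and $|f|_N\le CR\le Ch^{-A}$.
Hence the norm $\|\cdot\|_{(N)}$ of that sum is at most
\[
Ch^{-AN}\bigl(h^{J/3}\|w\|_{L^2(\cI)}+h^{-A}\|w\|_{L^2(\cE)}\bigr).
\]
Lemma~\ref{realize} and \eqref{small} also give
\[
\lambda^{-J/2}\|v\|_{(N+m+J+2)}\le Ch^{J-A(N+m)}\|w\|_{L^2(\cI)}.
\]
Since $\lambda^{N+m}h^{-A(N+m)}=h^{-B}$ and $J/3=B+1$, inequality
\eqref{apriori} yields
\[
\|w\|_{L^2(\cI\setminus\cE)}\le Ch\|w\|_{L^2(\cI)}+Ch^{-B}\|w\|_{L^2(\cE)}.
\]
For small $h_0$, we conclude that
$\|w\|_{L^2(\cI)}\le Ch^{-B}\|w\|_{L^2(\cE)}$.

It remains to discard the left component of $\cE$. Recall that
$\nu R\ge C^{-1}h^{-2}$ and $|\zeta|\le Ch^{-1/2}$. On $[-R,1-R]$, therefore,
\[
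\log|w|\le-C^{-1}h^{-2}+Ch^{-1/2}\log(1/h),
\]
while $\log|w|\ge-Ch^{-1/2}$ on $[0,1]$. For small $h_0$, the interval $[0,1]$
makes the larger contribution.
\end{proof}

\noindent\textbf{Third step (Bounds for the exponent).}
\emph{Inequalities \eqref{im} and \eqref{re} hold.}

\begin{proof}
Write $\zeta=\alpha+i\beta$, so that
\[
\alpha=-\frac12+\frac{\Im c}{2e},\qquad
\beta=-\frac{\Re c+\Tr F}{2e},
\]
and $\log|w(y)|=\nu y+\alpha\log\jp y-\beta\arg(y-i)$. For
$y\in[-h^{-1}-1,-h^{-1}]$ and $s\in[0,1]$, we have
\[
\nu|y-s|\le C,\qquad
\Bigl|\log\frac{\jp y}{\jp s}-\log\frac1h\Bigr|\le1,\qquad
\frac\pi4\le\arg(s-i)-\arg(y-i)\le\pi.
\]
With $\beta_\pm=\max\{\pm\beta,0\}$, inequality \eqref{growth} thus implies
\begin{equation}\label{key}
\alpha\log\frac1h-|\alpha|+\frac\pi4\beta_+-\pi\beta_-
\le B\log\frac1h+C,\qquad 0<h\le\min\{e^2,h_0\}.
\end{equation}

First keep $\rho$ fixed and let $h\to0$. This gives $\alpha\le B$, that is,
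$\Im c\le(2B+1)e$. Under $(x,\xi)\mapsto(x,-\xi)$, the sign $\epsilon$ is
multiplied by $(-1)^m$ and $\Ps$ by $(-1)^{m-1}$. Hence $c$ changes sign,
whereas $e$ and $\Tr F$ do not change. We obtain \eqref{im}, and with it
$|\alpha|\le B+1$.

Now take $h=\min\{e^2,h_0\}$. If $\beta>0$, then \eqref{key} gives
$\beta\le C\log(2+1/e)$. In every case, therefore,
\[
-\Re c\le\Tr F+Ce\log(2+1/e).
\]
Replacing $\xi$ by $-\xi$ once more, we arrive at \eqref{re}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Quasianalytic coefficients}

We use two results on o-minimal structures. If $C^M$ is quasianalytic, the
restrictions of real $C^M$ functions to compact boxes are definable in a
polynomially bounded o-minimal expansion of the real field
(\textsc{Rolin--Speissegger--Wilkie} \cite{RSW}). In such a structure, a
definable function of $s>0$ either vanishes for small $s$ or is asymptotic to
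$c_1s^q$ as $s\to0$, with $c_1\ne0$ and $q\in\R$ (\textsc{Miller} \cite{Mi}).
For analytic coefficients, this is the Puiseux expansion of a subanalytic
function.

\begin{proof}[Proof of Theorem~\textup{\ref{main}\,(b)}]
We may assume that $K$ is a box. Let $\delta(\rho)$ be the left-hand side of
\eqref{Mel}, and set
\[
f(s)=\sup\bigl(\{0\}\cup\{\delta(\rho):\rho\in\Sigma_K,\ e(\rho)\le s\}\bigr).
\]
Since $e$ and $\Tr F$ are semialgebraic functions of the matrix $F$, the
function $f$ is definable. By part (a), $f(s)\le Cs\log(2+1/s)$, because the
right-hand side increases with $s$. This rules out $f(s)\sim c_1s^q$ with
$q<1$. Hence $f(s)\le Cs$ for small $s$, and then for all $s\ge0$, as $f$ is
bounded. Taking $s=e(\rho)$ gives \eqref{Mel}.
\end{proof}

\subsection{Wave operators on groups of step two}

In this subsection, the variables are $x=(x_0,\dots,x_n)$, $y\in\R^l$, and
$z\in\R^{l'}$. The set $\Omega$ is the whole space, and $I=\R$. Consider
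\begin{equation}\label{group}
P=-L_0^2+\sum_{j=1}^nL_j^2+b(z)\cdot D_y,
\end{equation}
where
\[
L_0=D_{x_0},\qquad
L_j=D_{x_j}+\sum_{k=0}^nx_k\,a_{jk}(z)\cdot D_y,\quad1\le j\le n,
\]
with smooth $a_{jk}\colon\R^{l'}\to\R^l$ and $b\colon\R^{l'}\to\C^l$. For fixed
$z$, the fields $iL_j$ generate a nilpotent Lie algebra of step at most two,
whose structure constants can be prescribed at will.

\begin{theorem}\label{nil}
The Cauchy problem for \eqref{group} is well-posed if and only if \eqref{im}
and \eqref{re} hold on every $\Sigma_K$. If $a_{jk}$ and $b$ are analytic, it
is well-posed if and only if \eqref{Mel} holds for every $K$.
\end{theorem}

By Theorem~\ref{main}\,(a),\,(b), only the sufficiency of \eqref{im},
\eqref{re} has to be shown. Let $\ell_j$ be the symbol of $L_j$, and put
$\epsilon_0=-1$ and $\epsilon_j=1$ for $j\ge1$. Then $\Sigma$ is given by
$\ell_0=\dots=\ell_n=0$, and
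$F_\rho X=\sum_j\epsilon_j\,d\ell_j(X)H_{\ell_j}$. Consequently, the nonzero
eigenvalues of $F_\rho$, which come in pairs of opposite sign, are those of the
map
\[
\cF\colon\ell\mapsto\tfrac12\{p,\ell\}=\sum_j\epsilon_j\{\ell_j,\ell\}\,\ell_j
\]
on the real span of $\ell_0,\dots,\ell_n$. This map depends only on $(z,\eta)$,
and linearly on $\eta$.

From now on, $z$ stays in a compact set. Put $c=\Ps=b(z)\cdot\eta$ and
$c_-=\max\{0,-\Re c-\Tr F\}$. We use \eqref{im} and \eqref{re} at the points
$(0,0,z;0,\eta/|\eta|,0)$. By homogeneity, they give
\begin{equation}\label{hyp}
|\Im c|\le Ce,\qquad c_-\le Ce\log(2+|\eta|/e).
\end{equation}
Let $\Pi_j$ and $\hat P$ be the operators in $x$ that arise from $L_j$ and $P$
on replacing $D_y$ by $\eta$. Write
\[
\|u\|_\gamma=\|\exp(-\gamma x_0)u\|,\qquad
\cN_\gamma(u)=\|u\|_\gamma+\sum_{j=0}^n\|\Pi_ju\|_\gamma.
\]

\begin{proposition}\label{energy}
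Assume \eqref{hyp}. There are $C$ and $r$, independent of $z$, $\eta$, and
$\gamma\ge1$, such that
\begin{equation}\label{en}
\cN_\gamma(u)\le C\jp\eta^r\|\hat Pu\|_\gamma,
\qquad u\in C_0^\infty(\R^{1+n}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Factorization.} We decompose $p$ in the manner of \textsc{Ivrii}
\cite{Iv}, separately for each $(z,\eta)$. The map $\cF$ is skew for the
Lorentz form with matrix $\operatorname{diag}(\epsilon_j)$. Its flow therefore
acts on the rays of the closed forward cone. These rays form a closed ball, so
by Brouwer's theorem one of them is stationary. After an orthogonal change of
$\ell_1,\dots,\ell_n$, we obtain
\[
\cF\Lambda=e'\Lambda,\qquad\Lambda=\ell_0+s\ell_1,\qquad
0\le s\le1,\quad e'\in\R.
\]
This means that $\{\ell_0,\Lambda\}=-e'$, $\{\ell_1,\Lambda\}=se'$, and
$\{\ell_j,\Lambda\}=0$ for $j\ge2$. From $\{\Lambda,\Lambda\}=0$, we get
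$(1-s^2)e'=0$. Put $\Xi=\ell_0-s\ell_1$, $Z_1=(1-s^2)^{1/2}\ell_1$, and
$Z_j=\ell_j$ for $j\ge2$. Then
\[
p=-\Lambda\Xi+\sum_jZ_j^2,\qquad\{\Xi,\Lambda\}=-2e',\qquad\{Z_j,\Lambda\}=0.
\]

Modulo $\Lambda$, we have $\cF Z_j=\sum_k\{Z_k,Z_j\}Z_k$. If $s<1$, then
$e'=0$ and $\Lambda,Z_1,\dots,Z_n$ is a basis. If $s=1$, then $Z_1=0$ and
$\Lambda,Z_2,\dots,Z_n,\Xi$ is a basis. In either basis $\cF$ is block
triangular, and its trace is zero. It follows that $|e'|=e$, and that the
nonreal eigenvalues of $\cF$ are those of the skew-symmetric matrix
$(\{Z_k,Z_j\})$.

We now use the same letters for the operators with symbols $\Lambda,\Xi,Z_j$.
An orthogonal change of the $Z_j$ brings $(\{Z_k,Z_j\})$ to block diagonal
form, and the uncertainty inequality for each block shows that
\begin{equation}\label{melin}
H:=\sum_jZ_j^2\ge\Tr F.
\end{equation}
The operator $\Lambda$ is metaplectically equivalent to $D_{x_0}$. If $f$ is
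smooth and all its derivatives grow at most polynomially, then $f(\Lambda)$
preserves $\cS$, commutes with $H$, and satisfies
$\Xi f(\Lambda)-f(\Lambda)\Xi=2ie'f'(\Lambda)$. With
$\Lambda_\gamma=\Lambda-i\gamma$ and $\Xi_\gamma=\Xi-i\gamma$, the operator
$\hat P_\gamma=\exp(-\gamma x_0)\hat P\exp(\gamma x_0)$ is thus
\begin{align*}
\hat P_\gamma
&=-\tfrac12(\Lambda_\gamma\Xi_\gamma+\Xi_\gamma\Lambda_\gamma)+H+c\\
&=\Lambda_\gamma^{1/2}\bigl(-\Xi_\gamma+\Lambda_\gamma^{-1}(H+c)\bigr)
\Lambda_\gamma^{1/2}.
\end{align*}
The middle factor is of first order in $\Xi$ and has a smoothed Fuchsian term.

\emph{The weight.} Let $v\in\cS$, $\tilde v=\Lambda_\gamma^{1/2}v$, and
$\jp\tau_\gamma=(\gamma^2+\tau^2)^{1/2}$. Let $\Theta(\tau)>0$ be smooth, with
$\Theta'$ of compact support. With all functions of $\tau$ evaluated at
$\Lambda$,
\begin{multline*}
\Im\bigl(\Lambda_\gamma^{-1/2}\hat P_\gamma v,\Theta\tilde v\bigr)
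=\bigl((e'\Theta'+\gamma\Theta)\tilde v,\tilde v\bigr)\\
+\bigl(\Theta\jp\Lambda_\gamma^{-2}
(\gamma H+\gamma\Re c+\Lambda\Im c)\tilde v,\tilde v\bigr).
\end{multline*}
By \eqref{melin}, this is at least
$\bigl((e'\Theta'+(\gamma-q)\Theta)\tilde v,\tilde v\bigr)$, where
\[
q(\tau)=\frac{|\Im c|}{\jp\tau_\gamma}+\frac{\gamma c_-}{\jp\tau_\gamma^2}
\le\frac{\tau_0}{2\jp\tau_\gamma},\qquad\tau_0=2(|\Im c|+c_-).
\]

If $\tau_0\le1$, we take $\Theta=1$. Suppose that $\tau_0>1$. Since
$e\le C|\eta|$, condition \eqref{hyp} gives
$1<\tau_0\le C(e|\eta|)^{1/2}\le C|\eta|$. In particular, $e>0$ and
$|\eta|/e\le C|\eta|^2$. Choose $\chi\in C_0^\infty((-2,2))$ with
$0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and define $\Theta$ by
\[
e'\Theta'(\tau)=\chi(\tau/\tau_0)\,q(\tau)\,\Theta(\tau),\qquad\Theta(0)=1.
\]
Then, by \eqref{hyp},
\[
\log\frac{\sup\Theta}{\inf\Theta}
\le\frac{2|\Im c|}e\operatorname{arsinh}(2\tau_0)+\frac{\pi c_-}e
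\le C\log(2+|\eta|).
\]
This is the point at which the logarithm in \eqref{re} can be afforded.

In both cases, $e'\Theta'+(\gamma-q)\Theta\ge\Theta/2$. Moreover,
$\|\tilde v\|\ge\|v\|$, and $(\Lambda_\gamma^{-1/2})^*\Lambda_\gamma^{1/2}$ is
unitary. Hence
$\frac12(\inf\Theta)\|v\|^2\le(\sup\Theta)\|\hat P_\gamma v\|\|v\|$, and so
\[
\|u\|_\gamma\le C\jp\eta^{r-1}\|\hat Pu\|_\gamma
\]
for some $r\ge1$.

\emph{The derivatives.} The commutators of the $\Pi_j$ are constants of size
$O(|\eta|)$, and $c=O(|\eta|)$. Integration by parts therefore gives
\[
\Im\bigl(\exp(-2\gamma x_0)\hat Pu,\Pi_0u\bigr)
\ge\gamma\sum_{j=0}^n\|\Pi_ju\|_\gamma^2
-C|\eta|\,\|u\|_\gamma\sum_{j=0}^n\|\Pi_ju\|_\gamma.
\]
Thus $\sum_j\|\Pi_ju\|_\gamma\le C(\|\hat Pu\|_\gamma+|\eta|\|u\|_\gamma)$, and
\eqref{en} follows.
\end{proof}

The passage from \eqref{en} to well-posedness is carried out in
Appendix~\ref{exist}.

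\subsection{Non-quasianalytic coefficients}

\begin{proof}[Proof of Theorem~\textup{\ref{main}\,(c)}]
The numbers $s_0=1$ and $s_k=M_{k-1}/(kM_k)$, $k\ge1$, form a nonincreasing
summable sequence. We apply \cite[Theorem 1.3.5]{Ho} to the sequence
$\min\{s_k,\ve\}$, whose sum tends to zero with $\ve$. For each $j\ge1$, this
gives a nonnegative $\psi_j\in C_0^\infty((2^{-j-1},2^{-j}))$ with
$\max\psi_j=1$ and $|\psi_j^{(k)}|\le C_j2^kk!\,M_k$ for all $k$. Choose
$\ve_j\in(0,1)$ with $C_j\ve_j(1+\log(1/\ve_j))\le2^{-j}$, and put
\[
a=\sum_j\ve_j\psi_j,\qquad b=\sum_j\ve_j\log(1/\ve_j)\,\psi_j.
\]
Then $a,b\in C^M(\R)$ and $0\le b\le a\log(1/a)$.

The operator \eqref{example} has the form \eqref{group}, with $e=a(z)|\eta|$,
$\Tr F=0$, and real $\Ps=b(z)\eta$. As $|\eta|\le1$ on $\Sigma_K$, conditions
\eqref{im} and \eqref{re} hold. By Theorem~\ref{nil}, the Cauchy problem is
well-posed. Finally, choose $z_j$ with $\psi_j(z_j)=1$, and let $\rho_j$ be the
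covector $dy$ at the point $(0,0,0,z_j)$. Then $\rho_j\in\Sigma$,
$e(\rho_j)=\ve_j$, and $\Ps(\rho_j)=\ve_j\log(1/\ve_j)$.
\end{proof}

\begin{remark}
In this example, $\Sigma$ is a smooth manifold of codimension two on which $p$
vanishes exactly to second order. These customary assumptions therefore do not
restore \eqref{Mel}.
\end{remark}

\appendix
\section{Appendices}

\subsection{A weighted a priori inequality}

The following is a form of the classical inequality of \cite{IP}. We include
the proof because its uniformity is essential here.

\begin{lemma}\label{carleman}
Let \eqref{CP} be well-posed and let $K_1\subset\Omega_I$ be compact. There are
$C$ and $N$ such that, for all $\Gamma>0$ and $u\in C_0^\infty(K_1)$,
\begin{equation}\label{carl}
\|\exp(-\Gamma x_0)u\|\le
C\sum_{|\alpha|\le N}\|\exp(-\Gamma x_0)D^\alpha Pu\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $K_2\subset\Omega_I$ be a compact neighborhood of $K_1$, and choose
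$T_\pm\in I$ with $T_-<x_0<T_+$ on $K_2$. For $f\in C_0^\infty(K_2)$, let
$\mathcal Gf$ solve \eqref{CP} with $T=T_-$. By uniqueness, the graph of
$\mathcal G\colon C_0^\infty(K_2)\to C^\infty(\Omega)$ is closed. Hence
$\|\mathcal Gf\|_{L^2(K_1)}\le C\|f\|_{H^N}$ for some $N$. Uniqueness also
shows that $\mathcal GPu=u$ and that, for $T\in[T_-,T_+]$, the function
$\mathcal Gf$ vanishes in $\{x_0<T\}$ whenever $f$ does.

Extend $Pu$ from $\{x_0<T\}$ by Seeley's operator, and multiply by a fixed
function in $C_0^\infty(K_2)$ that equals $1$ on $K_1$. The result is an
$f\in C_0^\infty(K_2)$ with $f=Pu$ for $x_0<T$ and
$\|f\|_{H^N}\le C\|Pu\|_{H^N(x_0<T)}$, where $C$ does not depend on $T$. Since
$u=\mathcal Gf$ for $x_0<T$, we obtain
\[
\|u\|^2_{L^2(x_0<T)}\le C\|Pu\|^2_{H^N(x_0<T)}.
\]
In view of the support of $u$, this holds for all $T\in\R$. Integration against
$2\Gamma\exp(-2\Gamma T)\,dT$ gives \eqref{carl}.
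\end{proof}

\subsection{End of the proof of Theorem~\ref{nil}}\label{exist}

\emph{Forward solutions.} The principal part of $\hat P$ is the wave operator
in $x$. Let $\mathcal C$ be a translate of the closed forward light cone. For
$g\in C_0^\infty(\mathcal C)$, the equation $\hat Pu=g$ has a unique smooth
solution supported in $\mathcal C$, and this solution depends smoothly on
parameters. We claim that it satisfies \eqref{en} with $\gamma=1$.

Cutting off at large $x_0$, one sees that \eqref{en} holds for every smooth
function supported in $\mathcal C$ for which both sides are finite. The
commutators of the $\Pi_j$ are constants, so the energy
$\|u(x_0,\cdot)\|^2+\sum_j\|\Pi_ju(x_0,\cdot)\|^2$ grows at most exponentially
in $x_0$. Thus $\cN_\gamma(u)<\infty$ for large $\gamma$.

Let $\varphi$ be smooth and convex, with $\varphi=0$ on $(-\infty,0]$ and
$\varphi'=1$ on $[1,\infty)$. For $0<\ve\le1$, the function
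$u_T=\exp(-\ve\varphi(x_0-T))u$ satisfies
\[
|\hat Pu_T|\le|g|+C\ve\bigl(|u_T|+|\Pi_0u_T|\bigr).
\]
If $\gamma\ge1$ and $\cN_{\gamma+\ve}(u)<\infty$, then \eqref{en} applies to
$u_T$. The last term is absorbed when $\ve$ is small, depending on $\eta$ but
not on $\gamma$ or $T$. Letting $T\to\infty$ gives $\cN_\gamma(u)<\infty$.
After finitely many such steps we reach $\gamma=1$, which proves the claim.

\emph{Existence.} By the claim and causality, every smooth $u$ supported in
$\mathcal C$ satisfies
\begin{equation}\label{local}
\|u\|_{H^1(x_0<T)}\le
C_{T,\mathcal C}\jp\eta^{r+1}\|\hat Pu\|_{L^2(x_0<T+1)}.
\end{equation}
Given $f\in C_0^\infty$, let $\hat f$ be its Fourier transform in $y$, and let
$\hat u(x,\eta,z)$ be the forward solution of $\hat P\hat u=\hat f$. The
iterated commutators of $\hat P$ with $\partial_x$ and $\partial_z$ are
operators in $x$ of order at most one, with coefficients that are locally
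$O(\jp\eta^2)$. We apply \eqref{local} to $\partial_{x,z}^\alpha\hat u$ and use
induction on $|\alpha|$. It follows that all these derivatives decrease rapidly
in $\eta$, locally uniformly in $(x,z)$. The inverse Fourier transform of
$\hat u$ is a smooth solution of $Pu=f$, and it vanishes for $x_0<T$ if $f$
does.

\emph{Uniqueness.} Let $u$ be smooth, with $Pu=0$ and $u=0$ for $x_0<T$. Fix
$z$, so that $P$ becomes an operator in $(x,y)$ with polynomial coefficients.
Put $x'=(x_1,\dots,x_n)$ and
\[
\Phi=x_0+\tfrac12\jp{x'}+\ve\jp y.
\]
For $T_1\in\R$, the set $\{x_0\ge T,\ \Phi\le T_1\}$ is compact, and $|x|$ is
bounded on it independently of $\ve>0$. On this set,
$p(d\Phi)\le-1+(\frac12+C\ve)^2<0$ for small $\ve$. If the set met the support
of $u(\cdot,\cdot,z)$, then Holmgren's theorem would be contradicted at a point
where $\Phi$ attains its minimum on that support. Since $T_1$ is arbitrary,
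$u=0$. \qed

\end{document}
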